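\documentclass{amsart}
\usepackage{amssymb}
\newcommand\Aut{\operatorname{Aut}}
\newcommand\SAut{\operatorname{SAut}}
\newcommand\Comm{\operatorname{Comm}}
\newcommand\AComm{\operatorname{AComm}}
\newcommand\Sym{\operatorname{Sym}}
\newcommand\Z{\mathbb Z}
\newcommand\N{\mathbb N}
\newcommand\Fp{\mathbb F_p}
\newcommand\CC{\mathcal C}
\newcommand\HH{\mathcal H}
\newcommand\Sim{\mathcal S}
\newcommand\TT{\mathcal T}
\newcommand\hK{\widehat K}
\newcommand\tr{\tilde\rho}
\newcommand\tE{\tilde E}

\newtheorem{lem}{Lemma}[section]
\newtheorem{thm}[lem]{Theorem}
\newtheorem{prop}[lem]{Proposition}
\newtheorem{mainthm}{Theorem}
\renewcommand\themainthm{\Alph{mainthm}}
\newtheorem{maincor}[mainthm]{Corollary}

\begin{document}
\title[On finitely presented subgroups of commensurators]{On finitely
  presented subgroups of the commensurator of a free group}
\author{Claude}
\date{Autonomous unpublished manuscript}
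\begin{abstract}
  We prove that the abstract commensurator of a nonabelian free group
  is an ascending union of finitely presented groups, and that its
  smallest nontrivial normal subgroup is an ascending union of
  finitely presented simple groups.

  This follows from a dichotomy. The commensurator attached to an
  extension-closed class of finite groups is finitely presented if the
  class contains finitely many simple groups, and is not finitely
  generated otherwise.

  We also show that the commensurator of a free pro-$p$ group is not
  simple when $p\ge5$.
\end{abstract}
\maketitle

\section{Introduction}

Let $F$ be a free group of finite rank at least $2$. Its \emph{abstract
  commensurator} $\Comm(F)$ consists of the isomorphisms between
finite-index subgroups of $F$, two of them being identified if they
coincide on some finite-index subgroup. The automorphism groups of the
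finite-index subgroups generate a normal subgroup $\AComm(F)$.

The \emph{subindex} of a subgroup is the least $n$ for which it can be
joined to $F$ by a chain of subgroups with successive indices at most
$n$. This notion is due to Bartholdi and Bogopolski~\cite{BB}. They
observed that the isomorphisms between subgroups of subindex at most
$n$ form a subgroup, which we denote by $\Comm_{\le n}(F)$, and that
this subgroup misses an automorphism of a normal subgroup of large
prime index. Hence $\Comm(F)$ is not finitely generated. We use their
filtration for the opposite purpose, and ask whether unbounded
subindex is the only obstruction to finite generation, or even to
finite presentation.

The normal subgroups of $\Comm(F)$ are by now understood. Caprace
showed that there is a smallest nontrivial one, which is simple and
not finitely generated~\cite[Theorem~A.2]{Ca}. Barnea, Ershov, Le
Boudec, Reid, Vannacci and Weigel identified it with
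$\AComm(F)$~\cite{BEL}. Le Boudec proved that the quotient is free
Abelian of infinite rank, by showing that $\AComm(F)$ is the kernel of
a homomorphism $d$ which counts composition factors~\cite{LB}. Less is
known about finiteness properties. The finitely presented simple
groups of Burger and Mozes~\cite{BM} embed in $\Comm(F)$, and
\cite{BEL} constructs finitely generated simple subgroups from cyclic
covers. We have found no published proof that the groups $\Comm_{\le
  n}(F)$ are finitely generated.

By a \emph{class} we mean a class $\CC$ of finite groups, not all
trivial, which is closed under subgroups, quotients and extensions. A
subgroup of $F$ is \emph{$\CC$-open} if it contains a normal subgroup
with quotient in $\CC$. The isomorphisms between $\CC$-open subgroups
form a subgroup $\Comm_\CC(F)$ of $\Comm(F)$.

\begin{mainthm}\label{thm:main}
  For a class $\CC$, the following are equivalent:
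  \begin{enumerate}
  \item $\CC$ contains only finitely many simple groups, up to
    isomorphism;
  \item $\Comm_\CC(F)$ is finitely generated;
  \item $\Comm_\CC(F)$ is finitely presented.
  \end{enumerate}
  In this case the kernel $K$ of $d$ in $\Comm_\CC(F)$ is finitely
  presented as well. It has a simple subgroup of index at most $2$,
  and is itself simple if $\Z/2\in\CC$.
\end{mainthm}

\noindent Applied to classes with more and more non-Abelian simple
groups, this gives
\begin{maincor}\label{cor:union}
  The group $\Comm_{\le n}(F)$ is finitely presented for every
  $n\ge2$. Thus $\Comm(F)$ is an ascending union of finitely presented
  groups. Moreover, $\AComm(F)$ is an ascending union of finitely
  presented simple groups.
\end{maincor}

\begin{maincor}\label{cor:embed}
  Let $\Lambda$ be a finitely generated group containing $F$ as a
  commensurated subgroup. Suppose that no nontrivial element of
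  $\Lambda$ centralizes a finite-index subgroup of $F$. Then $\Lambda$
  embeds in a finitely presented group in which $F$ is still
  commensurated. This group may be chosen simple if $\Lambda$ has
  finite abelianization.
\end{maincor}

One may also consider the commensurator of a completion of $F$. The
question whether the commensurator of a free pro-$p$ group is simple,
or at least topologically simple, appears in~\cite[page~349]{CM} and
is left open in~\cite{BEL}. A short independent argument answers it
for all but two primes:
\begin{mainthm}\label{thm:prop}
  Let $\mathbf F$ be a nonabelian free pro-$p$ group of finite rank,
  with $p\ge5$. Then $\Comm(\mathbf F)$ has an open normal subgroup of
  index $(p-1)/2$.
\end{mainthm}
\noindent We do not settle the cases $p=2,3$, nor whether
$\Comm(\mathbf F)$ is virtually simple.

To prove Theorem~\ref{thm:main}, we show that $K$ is a retract of a
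finitely presented group $\hK$ which records only the subgroups of
small index. Up to isomorphism, a deep subgroup $U$ is an intersection
of several independent normal subgroups of a shallower group, and we
rebuild $\Aut(U)$ inside $\hK$ from automorphisms which see only one
of them. The commutator calculus is modelled on the work of Krsti\'c
and McCool on Steinberg groups~\cite{KM}, the centrality argument on
that for $K_2$~\cite{Mi}, and both are applied to Gersten's
presentation~\cite{Ge}. The next section sets up the retraction.

\section{Heights and liftings}

Maps are composed from right to left. We write $\bar a=a^{-1}$ and
$\{x,u\}=x^{-1}uxu^{-1}$, so that $uxu^{-1}=x\{x,u\}$. Roots are
unique in $F$, so two representatives of an element of $\Comm(F)$
agree wherever both are defined~\cite[Lemma~2.4]{BB}. We regard $F$,
and $\Aut(A)$ for $A$ of finite index, as subgroups of $\Comm(F)$. The
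automorphisms of determinant $1$ on $A/[A,A]$ form the group
$\SAut(A)$. It is generated by Nielsen moves, and is perfect in rank
at least $3$.

Let $\Sim$ be the set of isomorphism types of simple groups in
$\CC$. Call $A\leqslant F$ \emph{admissible} if it is subnormal of
finite index and the factors of a composition series from $A$ to $F$
lie in $\Sim$. Its \emph{height} $h(A)\in\N^\Sim$ counts these
factors, and $\delta_Q$ denotes the unit vector at
$Q\in\Sim$. Admissible subgroups are $\CC$-open and are closed under
intersection. Those of equal height have equal index, so are
isomorphic. By passing to normal cores, every $g\in\Comm_\CC(F)$ is
represented by an isomorphism $A\to B$ between admissible subgroups,
and $d(g)=h(B)-h(A)$ is a well-defined
homomorphism~\cite[\S2]{LB}. Neither $\Comm_\CC(F)$ nor $K$ changes if
$F$ is replaced by an admissible subgroup.

The first lemma is the argument of~\cite{BB}, with simple groups in
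place of primes.

\begin{lem}\label{lem:necessary}
  If $\Sim$ is infinite, then $\Comm_\CC(F)$ is not finitely
  generated.
\end{lem}
\begin{proof}
  Otherwise $\Comm_\CC(F)=\Comm_{\CC'}(F)$ for a class
  $\CC'\subset\CC$ with finitely many simple groups, namely the
  sections of the composition factors met in the generators. Take
  $Q\in\Sim$ outside $\CC'$. Replacing $F$ by a $\CC'$-admissible
  subgroup, we may assume that $F$ has a basis consisting of letters
  indexed by $Q\setminus\{1\}$ and of further letters
  $y,y',\dots$. Let $H$ be the kernel of the obvious map $F\to Q$, and
  let $\beta$ send $y$ to $yy'$ and fix the rest of the Schreier basis
  of $H$.

  Now $\beta$ is equivalent to an isomorphism $A\to B$ between
  $\CC'$-open subgroups, and $AH=BH=F$ since $Q\notin\CC'$. By the
  common extension lemma~\cite[Lemma~2.6]{BB}, $\beta$ extends to an
  automorphism of $F$. The extension fixes a power of every letter
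  other than $y$, so it fixes these letters. It also fixes $uy\bar u$
  for a letter $u\notin H$. Hence it fixes $y$, a contradiction.
\end{proof}

From now on $\Sim$ is finite, and the rank of $F$ is large in terms of
$\CC$. An \emph{ideal} is a nonempty subset $\HH\subset\N^\Sim$ which
is closed under decreasing coordinates. It defines a category whose
objects are the admissible subgroups with height in $\HH$. The
morphisms are the embeddings $f:A\to B$ such that $f(A)$ is admissible
and has the same height as $A$. Every morphism represents an element
of $K$.

Let $\hK$ be a group with a homomorphism to $K$. A \emph{lifting over
  $\HH$} is a map $\Phi$ from morphisms to $\hK$ which respects
composition, sends inclusions to $1$, and is such that $\Phi(f)$ lies
over the class of $f$. Note that $\Phi(f)$ is unchanged when $f$ is
restricted to a smaller object.

\begin{lem}\label{lem:start}
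  For every finite ideal $\HH$ there is a lifting over $\HH$ with
  values in a finitely presented group $\hK$.
\end{lem}
\begin{proof}
  Take a generator $\Phi(f)$ for each isomorphism $f$ between objects,
  with relations $\Phi(f'f)=\Phi(f')\Phi(f)$ and
  $\Phi(f)=\Phi(f|_{A'})$. There are finitely many objects and their
  automorphism groups are finitely presented, so the relations of the
  first kind define a finitely presented group. Those of the second
  kind are needed only for generators of the groupoid of isomorphisms
  of pairs $A'\leqslant A$. This groupoid has finitely many objects,
  and its vertex groups have finite index in the groups $\Aut(A)$, so
  it is finitely generated. Finally, every morphism is an isomorphism
  followed by an inclusion.
\end{proof}

\begin{lem}\label{lem:retract}
  If there is a lifting over $\N^\Sim$ with values in a finitely
  presented group $\hK$, then $K$ is finitely presented.
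\end{lem}
\begin{proof}
  Two representatives of $g\in K$ have a common restriction, and
  representatives of two elements become composable after
  restriction. So $\Phi$ induces a homomorphic section $K\to\hK$. A
  retract of a finitely presented group is finitely presented.
\end{proof}

\section{Stabilizers of finite quotients}

Let $W$ be free on a finite set $Z$. A word \emph{omits} $a\in
Z^{\pm1}$ if it contains neither $a$ nor $\bar a$. For such a word
$w$, let $\rho_a(w)$ send $a$ to $aw$ and fix the other letters; it
depends homomorphically on $w$. The \emph{turn}
$\kappa_b(u)=\rho_b(u)\rho_{\bar b}(u)$ sends $b$ to $\bar ubu$. Given
an epimorphism $\psi$ from $W$ to a finite group $Q$, let $M_\psi$ be
generated by the $\rho_a(w)$ with $\psi(w)=1$. By Schreier's lemma,
words of length less than $2|Q|$ suffice. Part~(1) below is due to
Gilman~\cite{Gi}.

\begin{lem}\label{lem:gen}
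  Suppose that $|Z|$ is large in terms of $|Q|$. Then
  \begin{enumerate}
  \item $\SAut(W)$ acts transitively on the epimorphisms $W\to Q$;
  \item $M_\psi$ is normal in the stabilizer of $\psi$ in $\SAut(W)$,
    and for letters $b$ with $\psi(b)=1$ the class of $\kappa_b(u)$
    modulo $M_\psi$ depends only on $\psi(u)$;
  \item for any one such letter $b$, this stabilizer is generated by
    $M_\psi$ and the turns $\kappa_b(u)$.
  \end{enumerate}
\end{lem}
\begin{proof}
  We first show that $\mu^{-1}M_\psi\mu=M_{\psi\mu}$ for
  $\mu\in\SAut(W)$. It suffices to conjugate one of the short
  generators $\rho_c(w)$ by a Nielsen move $\mu=\rho_a(a')$. Choose
  distinct letters $y,y'$ not yet involved, with $\psi(y)=\psi(y')$,
  and put $u=y\bar y'$. Then $\rho_c(w)=\{\rho_c(u),\rho_y(\bar
  y'wy')\}$. The conjugate of the second entry is $\rho_y(\mu^{-1}(\bar
  y'wy'))$. The conjugate of the first is
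  \[\rho_a(\bar a'ua'),\qquad\rho_a(u)\rho_{a'}(u),\qquad
  \rho_a(\bar a'ua')^{-1}\rho_{\bar a'}(u)\]
  for $c=a,a',\bar a'$ respectively, and is $\rho_c(u)$ otherwise. All
  these lie in $M_{\psi\mu}$. This gives normality. The rest of (2)
  follows, since $M_\psi$ contains $\kappa_b(u)$ when $\psi(u)=1$, as
  well as a signed transposition of any two letters killed by $\psi$.

  View $\alpha\in\SAut(W)$ as a path from $\psi$ to $\psi\alpha$, and
  write $\alpha\equiv\alpha'$ if $\alpha'\alpha^{-1}\in M_\psi$. By
  the above, this congruence is compatible with concatenation. The
  class of the move $\rho_a(w)$ depends only on $a$ and
  $\psi(w)$. Suppose that $\psi(J)$ generates $Q$ for some $J\subset
  Z$, and consider a path which moves no letter of $J$. Up to
  congruence all its words $w$ can be written in the letters of $J$,
  and then moves with different $a\in Z^{\pm1}$ commute. In
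  particular,
  \begin{equation}\label{eq:right}
    \parbox{.82\textwidth}{if such a path consists of \emph{right
        moves} $\rho_a(w)$ with $a\in Z$, then its class is determined
      by its endpoints.}\tag{$*$}
  \end{equation}

  Choose at least $2\log_2|Q|+5$ disjoint blocks $B_i\subset
  Z\setminus\{b\}$ of $|Q|$ letters, and epimorphisms $\psi_i$ which
  are trivial outside $B_i$. A set of letters is \emph{spare} for
  $\psi$ if the image of its complement generates $Q$. If $B_i$ is
  spare, let $p(\psi,i)$ be the path to $\psi_i$ which first adjusts
  the values on $B_i$ and then clears all other values, both by right
  moves. By~\eqref{eq:right} its class is well defined.

  Suppose that $B_i\cup B_j$ is spare. Let $q$ adjust both blocks and
  then clear the other letters. By~\eqref{eq:right}, $p(\psi,i)\equiv
  qr$ and $p(\psi,j)\equiv qr'$, where $r$ clears $B_j$ and $r'$
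  clears $B_i$. Hence $p(\psi,j)\equiv p(\psi,i)c_{ij}$ with
  $c_{ij}=r^{-1}r'$ independent of $\psi$. Taking $\psi=\psi_l$ for a
  fourth block gives $c_{ij}c_{jk}\equiv c_{ik}$, where $c_{ii}=1$. A
  generating set of $Q$ contains one of size at most
  $\log_2|Q|$. Therefore spare blocks exist, and if $B_i$ and $B_j$
  are spare, then so are $B_i\cup B_l$ and $B_j\cup B_l$ for some
  other $l$. It follows that the class of $p(\psi)=p(\psi,i)c_{i1}$ is
  independent of $i$. This path ends at $\psi_1$, which proves~(1).

  Let $\mu$ be a Nielsen move from any $\psi'$ to $\psi''$, and let
  $B_i$ be spare for $\psi'$ and disjoint from the two letters of
  $\mu$. For $y\in B_i$ we have $\mu\rho_y(w)=\rho_y(\mu(w))\mu$, so
  $\mu$ can be exchanged with the adjustment of $B_i$. Thus the loop
  $p(\psi',i)^{-1}\mu\,p(\psi'',i)$ at $\psi_i$ is congruent to one
  which moves no letter of $B_i$. Such a loop is congruent to a
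  product of turns of letters outside $B_i$, and so by (2) to a turn
  of $b$. Finally, if $\psi(b)=1$, then the path $p(\psi)c_{i1}^{-1}$
  can be chosen without using $b$, so it conjugates turns of $b$ to
  turns of $b$. Writing a loop at $\psi$ as a product of Nielsen
  moves, we get~(3).
\end{proof}

\section{Slides}\label{sec:slides}

In this section and the next, $\Phi$ is a lifting over $\HH$, and $V$
is an admissible subgroup such that
\begin{equation}\label{eq:room}
  h(V)+\delta_Q+\delta_{Q'}\in\HH\qquad\text{for all }Q,Q'\in\Sim.\tag{$\dagger$}
\end{equation}
Fix a basis $I$ of $V$. A \emph{coordinate} $t$ is an epimorphism
$\varphi_t:V\to Q_t\in\Sim$ which maps a subset of $I$, the
\emph{letters of $t$}, bijectively onto $Q_t\setminus\{1\}$ and kills
the other letters. A \emph{frame} $R$ is a set of coordinates with
disjoint sets of letters; the remaining letters are \emph{idle}. Put
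\[U_R=\bigcap_{t\in R}\ker\varphi_t,\qquad P_R=V/U_R=\prod_{t\in R}Q_t.\]
If $\alpha\in K$ normalizes $U_R$ and $h(U_R)\in\HH$, we write
$\Phi(\alpha)$ for $\Phi(\alpha|_{U_R})$. This does not depend on $R$:
if $\alpha$ also normalizes $U_{R'}$, then it normalizes $U_RU_{R'}$.

We shall only use frames with at most $4|\Sim|+10$ coordinates, and
words in which the number of distinct letters is bounded in terms of
$\CC$. Each argument calls for a bounded number of additional idle
letters which occur nowhere in the data at hand. We call these letters
\emph{fresh}. They exist because the rank of $F$ is large.

Let $X_R$ be the covering of the rose on $I$ which corresponds to
$U_R$. Its vertex set is $P_R$, which acts by deck transformations. For
$a\in I^{\pm1}$ there is one oriented edge $a_g$ with label $a$ ending
at each vertex $g$. Idle letters label loops.

A \emph{slide} is a pair $(e,w)$, where $e$ is an oriented edge and
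$w\in U_R$, read from the end of $e$, traces a loop which does not
cross $e$ in either direction. It is \emph{plain} if $w$ omits the
label of $e$. The rule $e\mapsto ew$ defines an automorphism
$\rho(e,w)$ of the fundamental groupoid of $X_R$ on its vertex set,
and hence an element of $\SAut(U_R)$, which we denote in the same
way. Our aim is to lift slides to $\hK$ even when $h(U_R)\notin\HH$.

\begin{lem}\label{lem:calc}
  The following hold in any group.
  \begin{enumerate}
  \item Put $m=\{x,u\}$ and $n=\{u,v\}$. If
    $[x,v]=[m,u]=[m,n]=[n,v]=1$, then $\{x,n\}=\{m,v\}$.
  \item If $v$ commutes with $\{x,v'\}$, then
    $\{x,vv'\}=\{x,v\}\{x,v'\}$.
  \item If $x'$ commutes with $\{x,v\}$, then
    $\{xx',v\}=\{x,v\}\{x',v\}$.
  \end{enumerate}
\end{lem}
\begin{proof}
  Parts (2) and (3) are immediate. For (1), put $q=\{m,v\}$.
  Conjugating $uxu^{-1}=xm$ by $v$ gives $unxn^{-1}u^{-1}=xmq$, so
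  $\{x,n\}=u^{-1}qu$. Now $m$ commutes with $u$ and with
  $v^{-1}uv=un^{-1}$. Hence $q=m^{-1}\cdot vmv^{-1}$ commutes with $u$.
\end{proof}

For $H\subset P_R$ and $w\in U_R$ omitting $a$, put
$\rho_a(H,w)=\prod_{g\in H}\rho(a_g,w)$. If $y$ is fresh, then
\begin{equation}\label{eq:cut}
  \rho_a(H\cap H',w)=\{\rho_a(H,y),\rho_y(H',w)\}.\tag{$\ddagger$}
\end{equation}
A \emph{strip} is a subset of $P_R$ defined by a condition on at most
one coordinate. If $H$ is a strip, then $\rho_a(H,w)$ is called
\emph{basic}, and we set $\tr_a(H;w)=\Phi(\rho_a(H,w))$. Any two basic
elements normalize a common $U_{R'}$ with $|R'|\le2$. So
by~\eqref{eq:room}, every relation between them holds for their
lifts. In particular:
\begin{itemize}
\item[(C)] $\tr_a(H;w)$ and $\tr_b(H';w')$ commute if $w$ omits $b$,
  $w'$ omits $a$, and either $a\neq b$ or $H\cap H'=\emptyset$.
\end{itemize}
The case $b=\bar a$ is allowed here. For a list of strips, define
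recursively
\[\tr_a(H_1,\dots,H_k;w)=\{\tr_a(H_1;y),\tr_y(H_2,\dots,H_k;w)\},
\qquad y\text{ fresh}.\]
This is a word in lifts of basic elements, which we call its
\emph{factors}. Only the innermost factor, the one with $H_k$, involves
$w$.

\begin{lem}\label{lem:order}
  The element $\tr_a(H_1,\dots,H_k;w)$ depends neither on the fresh
  letters nor on the order of the strips.
\end{lem}
\begin{proof}
  For $k=2$ it equals $\Phi(\rho_a(H_1\cap H_2,w))$,
  by~\eqref{eq:cut}. Let $k\ge3$, and put $x=\tr_a(H_1;y)$,
  $u=\tr_y(H_2;y')$ and $v=\tr_{y'}(H_3,\dots,H_k;w)$. By induction,
  $m=\{x,u\}$ and $n=\{u,v\}$ can be rewritten with other fresh
  letters. The hypotheses of Lemma~\ref{lem:calc}(1) then follow
  from~(C), factor by factor. So our element $\{x,n\}$ equals
  $\{m,v\}$, which does not depend on $y$ and is symmetric in
  $H_1,H_2$. Induction gives the rest.
\end{proof}

\begin{prop}\label{prop:slides}
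  The slides of the graphs $X_R$ have lifts $\tr(e,w)\in\hK$ with the
  following properties.
  \begin{itemize}
  \item[(S1)] $\tr(e,ww')=\tr(e,w)\tr(e,w')$.
  \item[(S2)] If $e'\ne e$ and the loop $w'$ does not cross $e$, then
    \[\tr(e',w')\,\tr(e,w)\,\tr(e',w')^{-1}=\tr\bigl(e,\rho(e',w')(w)\bigr).\]
  \item[(S3)] If $R'\subset R$ and $(e',w)$ is a slide of $X_{R'}$
    with $w\in U_R$, then $\tr(e',w)$ is the product of the commuting
    elements $\tr(e,w)$, over the edges $e$ of $X_R$ above $e'$.
  \item[(S4)] If $h(U_R)\in\HH$, then $\tr(e,w)=\Phi(\rho(e,w))$.
  \end{itemize}
\end{prop}
\begin{proof}
  \emph{Plain slides.} Define $\tr(a_g,w)$ by the list of the strips
  $\{g':g'_t=g_t\}$ for $t\in R$, or by the single strip $P_R$ if $R$
  is empty. Property (S1) follows by induction on the length of the
  list from Lemma~\ref{lem:calc}(2). The required commutation comes
  from (C), after a change of fresh letters.

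  We prove (S2) when $e=a_g$ and $w'$ omits $a$. If $e'$ has label
  $\bar a$, then all factors commute by (C). The same is true if
  $e'=a_{g'}$, provided both lists start with a coordinate in which
  $g$ and $g'$ differ. Otherwise no factor of $\tr(e',w')$ involves
  $a$. Let $\Phi(\beta)$ be one of these factors, and order the list
  of $\tr(e,w)$ so that the coordinate of $\beta$ comes last. Then
  $\Phi(\beta)$ commutes with all factors of $\tr(e,w)$ but the
  innermost, in which it replaces $w$ by the image under $\beta$ of
  the loop $w$ at $g$. Conjugating by one factor after another
  gives~(S2).

  For (S3) we may assume $R=R'\cup\{t\}$. Appending the strip $P_R$ to
  the list for $e'$ changes nothing, by~\eqref{eq:cut}. Now move this
  strip to the front. We get $\tr(e',w)=\{\prod_qx_q,v\}$, where
  $x_q=\tr_a(\{g_t=q\};y)$ for $q\in Q_t$. The elements $\{x_q,v\}$
  are the lifts $\tr(e,w)$. By (C) they commute with $x_{q'}$ for
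  $q'\ne q$, so Lemma~\ref{lem:calc}(3) applies.

  \emph{General slides.} If $e$ ends at $g$, put
  \[\tr(e,w)=\{\tr(e,y),\tr(y_g,w)\},\qquad y\text{ fresh}.\]
  Both entries are plain. If $(e,w)$ is plain, this agrees with the
  earlier definition, by (S1) and (S2). The plain case of (S2) also
  shows that $\tr(y_g,w)$ commutes with $\tr(e,y')$ for a second fresh
  letter $y'$, because $w$ does not cross $e$. So
  Lemma~\ref{lem:calc}(1) applies to $x=\tr(e,y)$, $u=\tr(y_g,y')$ and
  $v=\tr(y'_g,w)$, and shows that $y$ and $y'$ give the same
  result. Then (S1) follows from Lemma~\ref{lem:calc}(2), as before.

  For (S2), write $\tr(e',w')=\{\tr(e',y'),\tr(y'_{g'},w')\}$. Both
  entries commute with $\tr(e,y)$, and both act on $\tr(y_g,w)$
  through their action on the loop $w$. For (S3), apply the plain case
  to the two entries of $\tr(e',w)$, and note that terms belonging to
  different edges above $e'$ commute. Finally, (S4) holds because
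  $\tr(e,w)$ is a word in lifts of basic elements, all of which
  normalize $U_R$.
\end{proof}

\section{Lifting automorphism groups}

We use the following presentation, rewritten for our order of
composition.

\begin{thm}[\cite{Ge}]\label{thm:gersten}
  Let $W$ be free on a finite set $Z$ with $|Z|\ge3$. Then $\SAut(W)$
  is generated by the $E_{ab}=\rho_a(b)$, for $a,b\in Z^{\pm1}$ with
  $a\neq b^{\pm1}$, subject to the relations
  \begin{itemize}
  \item[(G1)] $E_{a\bar b}=E_{ab}^{-1}$;
  \item[(G2)] $[E_{ab},E_{cd}]=1$ if $a\notin\{c,d,\bar d\}$ and
    $b\notin\{c,\bar c\}$;
  \item[(G3)] $\{E_{ab},E_{bc}\}=E_{ac}$ if $a\ne c^{\pm1}$;
  \item[(G4)] $\omega_{ab}=\omega_{\bar a\bar b}$ and
    $\omega_{ab}^4=1$, where $\omega_{ab}=E_{ab}E_{b\bar a}E_{\bar
      a\bar b}$.
  \end{itemize}
\end{thm}
\noindent Here $\omega_{ab}$ is the signed transposition $a\mapsto b$,
$b\mapsto\bar a$.

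Order the frame $R$, and choose a spanning tree $\TT_t$ of each graph
$X_{\{t\}}$. The associated \emph{comb} $\TT\subset X_R$ consists of
the edges which, for some $t$, project into $\TT_t$ and have all
coordinates after $t$ trivial. It is a spanning tree, and the edges
outside it form a basis of $U_R$. We need two properties. First, every
edge lies outside some comb, since $X_{\{t\}}$ has no separating
edge. Second, if $e\notin\TT$, then there is $R'\subset R$ with
$|R'|\le2$ such that no edge with the same image in $X_{R'}$ as $e$
lies in $\TT$. Indeed, at most two coordinates are needed to witness
that $e\notin\TT$.

\begin{prop}\label{prop:saut}
  There is a homomorphism $\sigma_R:\SAut(U_R)\to\hK$ such that
  $\sigma_R(\rho(e,w))=\tr(e,w)$ for every slide.
\end{prop}
\begin{proof}
  Fix a comb $\TT$. In the corresponding basis, $E_{ab}$ is the slide
  of the edge $a$ along a loop which crosses only $b$ and edges of
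  $\TT$. Let $\tE_{ab}$ be its lift, and let $\Sigma\leqslant\hK$ be
  generated by these lifts. Relations (G1--G3) hold in $\Sigma$, by
  (S1) and (S2). In particular $\Sigma$ is perfect, and for any fixed
  basis element $c$ it is generated by the $\tE_{uc}$ and the
  $\tE_{c^{\pm1}u}$.

  \medskip
  \emph{Step 1: a central element.} Let $a$ be a basis element or its
  inverse, and let $c$ be a loop at the base vertex whose label is
  idle and differs from that of $a$. Put $x_u=\tE_{uc}$ and
  $k(u)=\tE_{cu}\tE_{\bar cu}$. The element
  \[D=k(a)\,x_a\,k(a)^{-1}x_{\bar a}\]
  maps to the identity automorphism of the groupoid. We claim that it
  is central in $\Sigma$.

  Choose $R'$ for the edge $a$ as above, and let $N$ be the kernel of
  $P_R\to P_{R'}$. The slides in $D$ move only $a$ and $c$, and cross
  only $a$, $c$ and edges of $\TT$. No $N$-translate of $a$ or $c$
  lies in a translate of $\TT$. Hence these slides project to slides
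  of $X_{R'}$, and their translates by different elements of $N$ have
  commuting lifts. By (S3) and (S4), the product of the translates
  $D_n$ of $D$, for $n\in N$, equals $\Phi(1)=1$.

  Let $c'$ be a loop with a fresh label. By (S2), $D$ commutes with
  every $\tE_{c'^{\pm1}u}$, since it acts trivially on loops. It
  commutes with $\tE_{uc'}$ for $u\notin\{a,c\}^{\pm1}$ by (G2). For
  $u\in\{a,c\}^{\pm1}$, the element $\tE_{uc'}$ commutes with all
  $D_n$ for $n\ne1$ by (S2), and so with $D$. The claim follows.

  \medskip
  \emph{Step 2: relations} (G4). Given $a,b$, choose $c$ with a fresh
  label. Write $x^\tau=\tau^{-1}x\tau$. For $\tau=\tE_{uv}$, relations
  (G1--G3) give
  \[x_{\bar u}^\tau=x_{\bar u},\qquad x_v^\tau=x_ux_v,\qquad
  (x_ux_{\bar v})^\tau=x_{\bar v}.\]
  Applying this to the three factors of
  $\omega=\tilde\omega_{ab}=\tE_{ab}\tE_{b\bar a}\tE_{\bar a\bar b}$,
  we get $x_{\bar a}^\omega=x_b$ and $x_b^\omega=x_a$. Also
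  $k(a)^\omega=k(b)^{-1}$ and $k(b)^\omega=k(a)$. By Step~1 it follows
  that $x_a^\omega=x_{\bar b}$ and $x_{\bar b}^\omega=x_{\bar a}$
  modulo the centre of $\Sigma$. The element $\tilde\omega_{\bar a\bar
    b}$ induces the same permutation, of order $4$. So the two
  relators in (G4) commute with these four $x_u$ modulo the
  centre. They commute with the other $x_u$ by (G2), and with the
  $\tE_{c^{\pm1}u}$ by (S2). Thus they lie in the second centre of
  $\Sigma$, which equals the centre because $\Sigma$ is perfect.

  By Theorem~\ref{thm:gersten}, $\Sigma$ is therefore a central
  extension of $\SAut(U_R)$. In a central extension the commutator of
  two lifts does not depend on their choice. So by (G3), a lift of a
  signed permutation $\pi\in\SAut(U_R)$ conjugates $\tE_{ab}$ to
  $\t E_{\pi a,\pi b}$. Conjugating $\omega$ by itself twice gives
  $\tilde\omega_{ab}=\tilde\omega_{\bar a\bar b}$. Moreover, the
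  central element $\zeta_R=\tilde\omega_{ab}^4$ is independent of
  $a,b$, and $\zeta_R^2=1$ because $\tilde\omega_{\bar
    ab}=\tilde\omega_{ab}^{-1}$.

  Compute $\zeta_R$ with two idle loops at the base vertex. Then (S3)
  gives $\zeta_R=\zeta_{R\cup\{t\}}^{|Q_t|}$. If $\Z/2\in\CC$, a fresh
  coordinate of order $2$ shows that $\zeta_R=1$. Otherwise all
  $|Q_t|$ are odd, and $\zeta_R=\zeta_\emptyset=1$ by (S4). So for each
  comb we have an isomorphism $\sigma_R:\SAut(U_R)\to\Sigma$ inverse
  to the projection.

  \medskip
  \emph{Step 3: all $\tr(e,w)$ lie in $\Sigma$.} For $e\notin\TT$ this
  follows from (S1). For $e\in\TT$ it suffices, by the definition of
  $\tr(e,w)$, to treat idle letters $w=y$. Call $e$ \emph{good} if all
  these $\tr(e,y)$ lie in $\Sigma$.

  If $e$ is good, then so is $\bar e$. Indeed, take a comb not
  containing $e$, let $a=e$, and let $c$ be the loop $y$ at the origin
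  of $e$. For this comb we know that $\tE_{\bar
    ac}=k(a)\tE_{ac}^{-1}k(a)^{-1}$. The left side is $\tr(\bar
  e,y)$. The right side involves only slides of $e$ and of idle loops.

  Next let $g\ne1$ be a vertex, and let $\Pi_g(y)$ be the product of
  the $\tr(e,y)$ over the oriented edges of $\TT$ ending at $g$. Choose
  $t$ with $g_t\ne1$, and put $H=\{g':g'_t=g_t\}$. The product of the
  $\rho_a(H,y)$ over all $a\ne y^{\pm1}$ is trivial in
  $\Aut(U_{\{t\}})$: it only drags the vertex $g_t$ of $X_{\{t\}}$
  around the loop $y$. By (S3) and (S4), it follows that $\prod_{g'\in
    H}\Pi_{g'}(y)\in\Sigma$. Conjugation by $\tr(y_g,y')\in\Sigma$
  multiplies this element by $\Pi_g(y')$. Hence $\Pi_g(y')\in\Sigma$
  for every idle $y'$. By induction from the leaves of $\TT$ towards
  the base vertex, all edges are good.
\end{proof}

By (S3), the maps $\sigma_R$ have the following property:
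\begin{itemize}
\item[(A)] if $\alpha$ is a product of slides of $X_R$ along words in
  $U_{R\cup\{t\}}$, then $\sigma_R(\alpha)=\sigma_{R\cup\{t\}}(\alpha)$.
\end{itemize}

We now extend $\sigma_R$ to $\Aut(U_R)$ by lifting an involution
$\varepsilon$ of determinant $-1$. Let $y$ be an idle letter.

If $\Z/2\notin\CC$, let $\varepsilon\in\Aut(V)$ invert $y$. It has
determinant $(-1)^{|P_R|}=-1$ on $U_R$. Put
$\sigma_R(\varepsilon)=\Phi(\varepsilon)$. This involution acts
correctly on lifts of basic elements, hence on all $\tr(e,w)$, so we
obtain a homomorphism.

If $\Z/2\in\CC$, let $\varepsilon\in\Aut(U_R)$ invert only the loop $y$
at the base vertex. For a fresh coordinate $z$ of order $2$, it
inverts two basis elements of $U_{R\cup\{z\}}$, so it is a product of
slides of $X_{R\cup\{z\}}$ along words in $y$ and $z$. Put
$\sigma_R(\varepsilon)=\sigma_{R\cup\{z\}}(\varepsilon)$. By (A),
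applied to $R\cup\{z,z'\}$, this involution is independent of $z$. It
acts correctly on the lift of any Nielsen move, as we see from (A) by
choosing $z$ fresh for that move.

In both cases the extension is independent of $y$, since two choices
of $\varepsilon$ differ by slides along idle words.

Say that $\alpha\in\Aut(U_R)$ \emph{ignores} a coordinate $t\notin R$
if, in the basis given by a comb, it fixes the elements labelled by
letters of $t$ and preserves the subgroup generated by the
others. Then
\begin{itemize}
\item[(B)] if $\alpha$ ignores $t$, then
  $\sigma_R(\alpha)=\sigma_{R\cup\{t\}}(\alpha)$.
\end{itemize}
Indeed, $\alpha$ is a product of Nielsen moves to which (A) applies,
and possibly of $\varepsilon$. For $\varepsilon$ the claim is the
definition if $\Z/2\notin\CC$ or $|Q_t|=2$. In the remaining case,
$\sigma_R(\varepsilon)=\sigma_{R\cup\{z\}}(\varepsilon)
=\sigma_{R\cup\{z,t\}}(\varepsilon)=\sigma_{R\cup\{t\}}(\varepsilon)$,
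by (A) and by (B) for $z$.

\begin{prop}\label{prop:coherent}
  If $R\cup\{t\}$ is a frame and $\alpha\in\Aut(U_R)$ preserves
  $\psi=\varphi_t|_{U_R}$, then
  $\sigma_R(\alpha)=\sigma_{R\cup\{t\}}(\alpha)$.
\end{prop}
\begin{proof}
  Let $y$ be idle for $R\cup\{t\}$. By Lemma~\ref{lem:gen}, the
  stabilizer of $\psi$ is generated by slides along words in
  $U_{R\cup\{t\}}$, by $\varepsilon$, and by the turns
  $\tau=\kappa_y(u)$, where $y$ is the loop at the base vertex and $u$
  is a letter of $t$. The slides are covered by (A), and $\varepsilon$
  by~(B).

  For $\tau$ we pass to a further cover. Let $t'$ be a fresh
  coordinate with $Q_{t'}=Q_t$. On $U_{R\cup\{t'\}}$, the automorphism
  $\tau$ is a product of $|Q_t|$ turns, all by elements with the same
  image under $\varphi_t$. By Lemma~\ref{lem:gen}(2) it is congruent
  to a turn by $u^{|Q_t|}$, and so is a product of slides along words
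  in $U_{R\cup\{t,t'\}}$. Since $\tau$ ignores $t'$ both on $U_R$ and
  on $U_{R\cup\{t\}}$, properties (A) and (B) give
  \[\sigma_R(\tau)=\sigma_{R\cup\{t'\}}(\tau)
  =\sigma_{R\cup\{t,t'\}}(\tau)=\sigma_{R\cup\{t\}}(\tau).\qedhere\]
\end{proof}

\begin{lem}\label{lem:agree}
  Suppose that $h(U_R)\in\HH$. If $\Z/2\in\CC$, suppose also that
  $h(U_R)+\delta_{\Z/2}\in\HH$ or that $R$ has a coordinate of order
  $2$. Then $\sigma_R=\Phi$ on $\Aut(U_R)$.
\end{lem}
\begin{proof}
  The two maps agree on $\SAut(U_R)$ by (S4), so we need one element
  of determinant $-1$ on which they agree. If $\Z/2\notin\CC$, take
  $\varepsilon$. If $h(U_R)+\delta_{\Z/2}\in\HH$, take $\varepsilon$
  again and apply (S4) to $R\cup\{z\}$. If $t\in R$ has order $2$, take
  the turn $\tau\in\SAut(U_{R\setminus\{t\}})$ of an idle loop by the
  letter of $t$. It exchanges two basis vectors in the abelianization
  of $U_R$, and
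  $\sigma_R(\tau)=\sigma_{R\setminus\{t\}}(\tau)=\Phi(\tau)$ by
  Proposition~\ref{prop:coherent}.
\end{proof}

\section{Finite presentability}

\begin{lem}\label{lem:extend}
  Assume~\eqref{eq:room}. Let $T$ be a frame with $|T|\ge3$, put
  $U=U_T$ and $W_t=U_{T\setminus\{t\}}$, and let
  $h=h(U)\notin\HH$. Suppose that
  \begin{enumerate}
  \item for each $Q\in\Sim$, at least $\min(h_Q,2)$ coordinates of $T$
    have type $Q$;
  \item for each $t\in T$ we have $h(W_t)\in\HH$, and
    $\sigma_{T\setminus\{t\}}=\Phi$ on $\Aut(W_t)$.
  \end{enumerate}
  Then $\Phi$ extends to a lifting over $\HH\cup\{h\}$ which equals
  $\sigma_T$ on $\Aut(U)$.
\end{lem}
\begin{proof}
  By (2) and Proposition~\ref{prop:coherent}, $\sigma_T=\Phi$ on the
  automorphisms of $W_t$ which preserve $\varphi_t$. Let
  $\nu\in\Aut(V)$ either permute the letters of a coordinate $t$ by an
  automorphism of $Q_t$, or exchange two coordinates of the same
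  type. Since $\nu$ preserves a third coordinate,
  $\sigma_T(\nu)=\Phi(\nu)$. Hence $\sigma_T=\Phi$ on the whole
  stabilizer of $U$ in $\Aut(W_t)$.

  Call a morphism $f:U\to W$ a \emph{step} of type $Q$ if $f(U)$ is
  normal in $W$ with quotient $Q\in\Sim$. For each $Q$ with $h_Q>0$
  choose $t\in T$ of type $Q$, and let $\iota_t:U\to W_t$ be the
  inclusion. By Lemma~\ref{lem:gen}(1), every step of type $Q$ has the
  form $f=\beta\iota_t\alpha$, with $\alpha\in\Aut(U)$ and $\beta$ an
  isomorphism. Put $\Phi(f)=\Phi(\beta)\sigma_T(\alpha)$. This is well
  defined by the first paragraph. If $t'$ has the same type as $t$,
  then $\iota_{t'}=\nu\iota_t\nu^{-1}$ for the exchange $\nu$, so
  $\Phi(\iota_{t'})=1$ as well.

  For any other morphism $f:U\to B$ which is not onto, choose a
  composition series $f(U)\triangleleft
  A\triangleleft\cdots\triangleleft B$, and let $\Phi(f)$ be the value
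  of the step $U\to A$. We show by induction on the length that this
  is independent of the series. Let $B',B''$ be the terms just below
  $B$ in two series. If $B'=B''$, induction applies. If $B'\cap
  B''\ne f(U)$, then by induction both values can be computed from a
  series through $B'\cap B''$. Otherwise $B/f(U)$ is a product of two
  simple groups. By (1) and Lemma~\ref{lem:gen}(1), there are $t\ne
  t'$ in $T$ and an isomorphism $\beta:U_{T\setminus\{t,t'\}}\to B$
  which carries $W_t,W_{t'}$ to $B',B''$. Then both values equal
  $\Phi(\beta)\sigma_T(\beta^{-1}f)$.

  By construction, this map respects composition with automorphisms of
  $U$ on one side and with old morphisms on the other. It sends
  inclusions of $U$ to $1$. Extend it to the other objects $U'$ of
  height $h$ by choosing isomorphisms $U'\to U$, with lifts chosen so
  that the inclusions $U'\to F$ are sent to $1$.
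\end{proof}

\begin{thm}\label{thm:fp}
  If $\Sim$ is finite, then $K$ is finitely presented.
\end{thm}
\begin{proof}
  Let $\|h\|$ be the sum of the coordinates of $h$, diminished by $1$
  if $\Z/2\in\CC$ and $h_{\Z/2}>0$. The sets $\HH_k=\{h:\|h\|\le k\}$
  are finite ideals. Lemma~\ref{lem:start} gives a lifting over
  $\HH_3$ with values in a finitely presented group $\hK$. By
  Lemma~\ref{lem:retract}, it suffices to extend a lifting from
  $\HH_k$ to $\HH_{k+1}$ for each $k\ge3$, keeping the same $\hK$.

  We add the heights with $\|h\|=k+1$ one after another. If
  $\Z/2\in\CC$, those with $h_{\Z/2}\le1$ come in pairs
  $h-\delta_{\Z/2},h$, and we add each pair at once. So let $h$ be an
  unpaired height or the larger member of a pair. Choose $V$ and a
  frame $T$, with $\min(h_Q,4)$ coordinates of each type $Q$, such
  that $h(U_T)=h$. Then $|T|\ge4$, and \eqref{eq:room} holds already
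  for $\HH_k$.

  If $h$ is unpaired, then all $W_t$ have height in $\HH_k$. When
  $\Z/2\in\CC$, each $T\setminus\{t\}$ still has a coordinate of order
  $2$. So Lemmas~\ref{lem:agree} and~\ref{lem:extend} apply.

  Suppose that $h_{\Z/2}=1$, and let $t_0\in T$ be the coordinate of
  order $2$. For $t\ne t_0$ and $R=T\setminus\{t_0,t\}$, both $h(U_R)$
  and $h(U_R)+\delta_{\Z/2}$ lie in $\HH_k$. So the same two lemmas,
  applied to $T\setminus\{t_0\}$, extend $\Phi$ to $h-\delta_{\Z/2}$,
  with $\Phi=\sigma_{T\setminus\{t_0\}}$ on $\Aut(W_{t_0})$. This is
  hypothesis (2) of Lemma~\ref{lem:extend} for $T$ and $t_0$. For
  $t\ne t_0$ that hypothesis follows from Lemma~\ref{lem:agree}, since
  $t_0\in T\setminus\{t\}$. Hence $\Phi$ extends to $h$.
\end{proof}

For simplicity we rely on~\cite[Theorem~C]{BEL}: if $A$ is a
nonabelian free group of finite rank and $\mathcal P$ is the class of
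finite $p$-groups, then $\Comm_{\mathcal P}(A)$ has a simple subgroup
of index at most $2$. The first paragraph of the next proof is the
analogue for $\CC$ of the description of $\ker d$ in~\cite{LB}.

\begin{prop}\label{prop:simple}
  Let $K_1$ be generated by the groups $\SAut(A)$, for $A$
  admissible. Then $K_1$ is simple and has index at most $2$ in
  $K$. If $\Z/2\in\CC$, then $K_1=K$.
\end{prop}
\begin{proof}
  We first show that $K$ is generated by the groups $\Aut(A)$. It
  suffices to show, by induction on the height, that admissible
  subgroups $A,B$ of equal height $h$ are conjugate under the group
  which these generate. Choose $A\triangleleft A_1$ and
  $B\triangleleft B_1$ with simple quotients $Q,Q'$ and $A_1,B_1$
  admissible. If $Q\cong Q'$, we may assume that $A_1=B_1$, and
  Lemma~\ref{lem:gen}(1) applies. Otherwise take an admissible
  subgroup of height $h-\delta_Q-\delta_{Q'}$ and a normal subgroup of
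  it with quotient $Q\times Q'$. By the first case, the latter is
  conjugate to both $A$ and $B$.

  The perfect group $\SAut(A)$ lies in $\SAut(A')$ for every
  characteristic admissible $A'\leqslant A$. Taking $A'$ inside the
  domain of a given element of $K$, we see that $K_1$ is normal. If
  $A'\triangleleft A$ has simple quotient $Q$, then a suitable
  inversion of a letter of $A$ preserves $A'$ and has determinant
  $(-1)^{|Q|}$ on it. So all inversions lie in $K_1$ if $\Z/2\in\CC$,
  and they are all congruent modulo $K_1$ otherwise.

  Let $1\ne N\triangleleft K_1$. A nontrivial $g\in N$ moves some
  $u\in F\leqslant K_1$, so $1\ne g(u)u^{-1}\in N\cap F$. Choose $p$
  with $\Z/p\in\CC$. For admissible $A$, the group $\Comm_{\mathcal
    P}(A)$ lies in $K$, and its simple subgroup $L$ of index at most
  $2$ contains $\SAut(A)$. Since $K_1$ is normal in $K$, it contains
  $L$. A nontrivial power of $g(u)u^{-1}$ lies in $L$, so $L\leqslant
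  N$. Thus $N=K_1$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
  Lemma~\ref{lem:necessary} shows that (2) implies (1). If (1) holds,
  then $\Comm_\CC(F)/K$ embeds in the finitely generated Abelian group
  $\Z^\Sim$, so Theorem~\ref{thm:fp} gives (3). The remaining
  assertions are Proposition~\ref{prop:simple}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:union}]
  Let $\CC_n$ consist of the finite groups whose composition factors
  are sections of $\Sym(n)$. A subgroup of subindex at most $n$ is
  $\CC_n$-open. Conversely, intersections of point stabilizers give
  each section of $\Sym(n)$ a chain down to $1$ with indices at most
  $n$, so admissible subgroups have subindex at most $n$. Hence
  $\Comm_{\le n}(F)=\Comm_{\CC_n}(F)$, and Theorem~\ref{thm:main}
  applies. The corresponding groups $K$ are finitely presented and
  simple. Their union is the kernel of $d$ in $\Comm(F)$, which is
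  $\AComm(F)$ by~\cite{LB}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:embed}]
  Conjugation embeds $\Lambda$ in $\Comm(F)$, and the image lies in
  some $\Comm_{\le n}(F)$. If $\Lambda$ has finite abelianization, then
  $d$ vanishes on it, so it lies in the corresponding group $K$.
\end{proof}

\section{Free pro-$p$ groups}

For the class of $p$-groups, Proposition~\ref{prop:simple} gives a
simple subgroup of index at most $2$. We finish by showing that this
bound fails after completion, because of a determinant. Here
$\Comm(\mathbf F)$ is formed from the continuous isomorphisms between
open subgroups, and contains $\mathbf F$ as an open subgroup.

Let $X$ be a basis of a free pro-$p$ group $\mathbf V$ of finite
rank. Write $[X]$ for the corresponding generator of the top exterior
power of $H_1(\mathbf V;\Fp)$, taken up to sign. If $\mathbf
U\leqslant\mathbf V$ is open, let $X_{\mathbf U}$ be a basis of the
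abstract free group $\mathbf U\cap\langle X\rangle$. It is a basis of
$\mathbf U$, and $[X_{\mathbf U}]$ does not depend on its choice.

\begin{lem}\label{lem:det}
  If $X,X'$ are bases of $\mathbf V$ and $[X']=\lambda[X]$, then
  $[X'_{\mathbf U}]=\lambda[X_{\mathbf U}]$.
\end{lem}
\begin{proof}
  Let $M=\Fp[\mathbf U\backslash\mathbf V]$, and let $J$ be the
  augmentation ideal of $\Fp[[\mathbf V]]$, which is a free module on
  the $x-1$ for $x\in X$. There is a natural exact sequence
  \[0\to H_1(\mathbf U;\Fp)\to M\otimes_{\Fp[[\mathbf V]]}J\to M\to\Fp\to0.\]
  Give its terms the bases $X_{\mathbf U}$, $(\mathbf
  U\backslash\mathbf V)\times X$, $\mathbf U\backslash\mathbf V$ and
  $1$. It is then the reduction of a based exact sequence over $\Z$,
  coming from the Schreier graph, so its determinant is $\pm1$. The
  same holds for $X'$. Now $M$ has a composition series with trivial
  factors. Hence the change of basis in the second term is block
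  triangular, with $|\mathbf V:\mathbf U|$ diagonal blocks of
  determinant $\pm\lambda$. Its determinant is $\pm\lambda$, because
  $\lambda^p=\lambda$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:prop}]
  Fix a basis $X$ of $\mathbf F$. For an isomorphism $g:\mathbf
  U\to\mathbf U'$ between open subgroups, define
  $\Delta(g)\in\Fp^\times/\{\pm1\}$ by $[g(X_{\mathbf
    U})]=\Delta(g)[X_{\mathbf U'}]$. By Lemma~\ref{lem:det},
  $\Delta(g)$ is unchanged when $g$ is restricted to an open
  subgroup. So $\Delta$ is a homomorphism on $\Comm(\mathbf F)$. It is
  trivial on $\mathbf F$, so its kernel is open. It is onto, since it
  takes the value $\lambda$ on the automorphism which raises one
  letter to the power $\lambda\in\{1,\dots,p-1\}$.
\end{proof}

\end{document}
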